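\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\fb}{\mathsf b}
\newcommand{\fs}{\mathsf s}
\newcommand{\ee}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\semi}{\mu_{\mathrm{sc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gaussian equivalence for convex programs]{Gaussian equivalence for convex programs with entrywise and spectral non-linearities}
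\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex programs over large symmetric matrices whose objective is the sum of a function of the entries and a function of the eigenvalues. The data are an orthogonally invariant matrix and independent labels on the entries. We prove a Gaussian equivalence principle which determines the limits of the minimum and of the minimizer: the entries feel the spectral term only through one Gaussian variable, and the eigenvalues feel the entrywise term only through one semicircular element. As examples we obtain the exact asymptotics of the Lov\'asz theta function of the random graph $G(N,p)$ for every $p$, and the sharp threshold for completing a symmetric matrix of proportional rank by nuclear norm minimization.
\end{abstract}
\maketitle

\section{Introduction}

A function can act on a symmetric matrix through the entries or through the eigenvalues. Speicher and Wendel \cite{SW} showed that a polynomial, applied entrywise to an orthogonally invariant matrix, has the same effect on the limiting eigenvalue distribution as a linear function plus an independent GOE. This extends the Gaussian equivalence principle for kernel matrices \cite{CS}. Their explanation is that some asymptotic rotational invariance survives the non-linearity.

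In statistics and optimization, the matrix of interest is often given only implicitly, as the solution of a convex program in which both kinds of non-linearity compete. Matrix completion \cite{CR}, robust principal component analysis \cite{CLMW}, the graphical lasso \cite{FHT} and the Lov\'asz theta function \cite{Lov} are all of this type. Our aim is to show that Gaussian equivalence extends to the solutions of such programs and determines them exactly.

Exact asymptotics for convex programs have mainly been available in two situations:
\begin{enumerate}
\item the two terms are linked by a Gaussian matrix, or a Haar rotation, which acts on the whole space of unknowns; see Gordon \cite{Gor} and \cite{BM,TOH,ALMT,MT}. For a matrix unknown this space has dimension about $N^2/2$, and the programs above contain no such rotation;
\item the unknown is a vector, and the non-linear matrix appears only as data; see Hu and Lu \cite{HL}.
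\end{enumerate}
Our main result, Theorem~\ref{thm:main}, treats a matrix unknown without any artificial rotation. It replaces the program by one for a single classical random variable and a single non-commutative random variable, which interact only through five real numbers.

We work out two consequences. Juh\'asz \cite{Juh} determined the theta function of $G(N,p)$ up to a constant factor in 1982; for the history of the question of the constant, and heuristic improvements of his bound, see Feige and Grinberg \cite{FG}. Theorem~\ref{thm:theta} gives the constant for every $p\in(0,1)$. It equals $1$ for $p=1/2$, but it is not $\sqrt{(1-p)/p}$ in general. (To our recollection, which we could not verify, a proof for $p=1/2$ by graph matrices has been announced by Potechin and Xu. We claim no priority for this value of $p$.) Theorem~\ref{thm:completion} gives the sharp sampling threshold for nuclear norm completion. For balanced signature it is the curve which Donoho, Gavish and Montanari \cite{DGM} found for Gaussian measurements.

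The proof rests on one Hilbert space which is at the same time a symmetric Fock space, for the entrywise product, and a full Fock space, for the matrix product. It is spanned by graph matrices in the sense of \cite{AMP}, which are close to the graph operations of Male \cite{Male}. Gaussian limits for such sums are classical \cite{Jan}. Jones and Pesenti \cite{JP} used them for iterative algorithms with vector unknowns; see also \cite{GJKP}, and \cite{CE} for a free probabilistic state evolution in a different model. The form of our limiting program is modelled on Gordon's auxiliary problem.

Throughout, $\tr$ is the normalized trace, $\|X\|^2=\tr(XX^T)$, $\|X\|_\op$ is the operator norm and $X\circ Y$ is the entrywise product. The standard semicircle distribution is $\semi$. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$.

\section{Classical and free description of network matrices}

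Let $\omega_{ij}=\omega_{ji}$, for $1\le i<j\le N$, be independent standard Gaussian vectors in $\RR^2$. An \emph{edge function} is a non-constant member of the orthonormal basis of Hermite polynomials in two variables.

\begin{definition}
A \emph{network} $\Gamma$ is a finite simple graph with two distinct terminals, the source $o$ and the sink $o'$, such that every vertex lies on a self-avoiding path from $o$ to $o'$. Each edge $\{k,l\}$ carries an edge function $\chi_{kl}$. With $V$ the vertex set, we put
$$M_N(\Gamma)_{ij}=N^{-(|V|-1)/2}\sum_\iota\ \prod_{\{k,l\}}\chi_{kl}(\omega_{\iota(k)\iota(l)}),$$
where $\iota:V\to\{1,\dots,N\}$ runs over the injections with $\iota(o)=i$ and $\iota(o')=j$.
\end{definition}

Isomorphisms have to preserve each terminal and the edge functions, and we identify isomorphic networks. Exchanging the terminals gives $\Gamma^T$. We add two symbols $I=I^T$ and $J=J^T$: the matrix $M_N(I)$ is the identity, and $M_N(J)$ has zero diagonal and all other entries equal to $N^{-1/2}$.

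Let $\cH$ be the real Hilbert space with orthogonal basis $I$, $J$ and all networks, where
$$\|I\|=\|J\|=1,\qquad \|\Gamma\|^2=|\mathrm{Aut}\,\Gamma|.$$
We extend $M_N$ linearly to the space $\cD$ of finite linear combinations. Orthonormality of the edge functions gives $\EE\|M_N(v)\|^2\to\|v\|^2$ for $v\in\cD$. For random matrices $X_N$ and $v\in\cH$ we write $X_N\to v$ if for every $\ee>0$ there is $v'\in\cD$ with
$$\|v-v'\|<\ee,\qquad \limsup_N\EE\|X_N-M_N(v')\|^2<\ee^2 .$$
By a diagonal argument, every $v$ is such a limit, and every symmetric $v$ is a limit of symmetric matrices. Networks can be taken apart in two ways, and this gives two pictures of $\cH$.

\subsection*{The classical picture}
A network is a \emph{strand} if its terminals are not adjacent and its inner vertices induce a connected graph. Every network is, uniquely, a parallel connection of strands $\Gamma_1,\dots,\Gamma_k$ and possibly one direct edge with function $\chi$. Take a standard Gaussian vector $\omega\in\RR^2$ and, for each strand, a centered Gaussian variable $g_\Gamma$ of variance $\|\Gamma\|^2$, all independent. We identify the network with
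$$\chi(\omega)\,:\!g_{\Gamma_1}\cdots g_{\Gamma_k}\!:$$
(a Wick product, with $\chi=1$ if there is no direct edge), and $J$ with the constant $1$. Automorphisms can permute equal strands, so the norms agree. Thus $J$ and the networks span the $L^2$-space of these Gaussian variables \cite{Jan}. We call the $g_\Gamma$ and the two components of $\omega$ the \emph{coordinates}; each of them is a network. For $v\in\cH$ we denote by $v^c$ its component orthogonal to $I$, regarded as a random variable. Note that $\EE v^c=\langle v,J\rangle$.

\subsection*{The free picture}
A network is \emph{prime} if no inner vertex separates the terminals. Every network is, uniquely, a series connection $\Gamma_1\Gamma_2\cdots\Gamma_k$ of primes, and the norms multiply. Thus $I$ and the networks span the full Fock space over the closed span $\cK$ of the primes, with vacuum $I$. Let $\ell$ denote the creation operators. The operators $\ell(\Gamma)+\ell(\Gamma^T)^*$ generate a von Neumann algebra $\cM$ on which the vacuum state $\tau$ is a trace, and the complexified Fock space is $L^2(\cM,\tau)$.

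We use the following standard facts \cite{NS,BS}. Orthonormal symmetric vectors of $\cK$ are free standard semicircular elements. Every network is an element of $\cM$, with adjoint $\Gamma^T$, and
\begin{equation}\label{eq:wick}
\Gamma\cdot\Lambda=\sum\langle(\Gamma'')^T,\Lambda''\rangle\,\Gamma'\Lambda' .
\end{equation}
The sum is over all series factorizations $\Gamma=\Gamma'\Gamma''$ and $\Lambda=\Lambda''\Lambda'$, where factors may be $I$. For $v\in\cH$ we denote by $v^f$ its component orthogonal to $J$, regarded as an element of $L^2(\cM,\tau)$. Note that $\tau(v^f)=\langle v,I\rangle$.

\subsection*{The relation between the two pictures}
Let $z$ be the single edge whose function is the first component of $\omega$. Let $\cG$ be the closed span of $z$ and the non-prime networks, and let $\cR$ be the closed span of the primes other than $z$. Then
\begin{equation}\label{eq:decomp}
\cH=\RR I\oplus\RR J\oplus\cG\oplus\cR .
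\end{equation}
A non-prime network is a strand, since it contains neither a direct edge nor two internally disjoint paths between the terminals. Hence:
\begin{itemize}
\item in the classical picture, $\cG$ consists of jointly Gaussian variables which are independent of the second component of $\omega$;
\item in the free picture, every symmetric unit vector of $\cR$ is a standard semicircular element which is free from $z$.
\end{itemize}
The two pictures describe the two products of matrices. We prove this in Appendix~\ref{app:products}.

\begin{proposition}\label{prop:products}
\begin{enumerate}
\item If $v,w\in\cD$ are orthogonal to $J$, then $M_N(v)M_N(w)\to v\cdot w$, the product in $\cM$.
\item If $\Gamma$ is a coordinate and $w\in\cD$ is orthogonal to $I$, then $\sqrt N M_N(\Gamma)\circ M_N(w)\to\Gamma^cw^c$, the product of random variables.
\end{enumerate}
\end{proposition}

Network matrices have zero diagonal, and $\tr(M_N(J)M_N(\Gamma))$ has $L^2$-norm $O(1/N)$ by orthogonality. Taking traces in (1) therefore shows that
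\begin{equation}\label{eq:inner}
X_N\to v,\quad Y_N\to w\qquad\Longrightarrow\qquad \tr(X_NY_N^T)\to\langle v,w\rangle\ \text{ in }L^1 .
\end{equation}

\section{Application of non-linear functions}

We pass from products to general functions by way of resolvents, so that no bounds on operator norms are needed.

\begin{lemma}\label{lem:calculus}
Let $\cD'\subset\cD$ be a subspace and let $T:\cD'\to\cD'$ be essentially selfadjoint in $\overline{\cD'}$. Let $T_N$ be random selfadjoint operators on the space of $N\times N$ matrices such that $T_NM_N(w)\to Tw$ for all $w\in\cD'$. If $X_N\to v\in\overline{\cD'}$, then $h(T_N)X_N\to h(T)v$ for every bounded continuous $h$.
\end{lemma}

\begin{proof}
We complexify. For $h(u)=(u-\zeta)^{-1}$ with $\zeta\notin\RR$, the operators $h(T_N)$ are uniformly bounded. This gives the claim for $v\in(T-\zeta)\cD'$, and then, by density, for all $v$. Linear combinations of these functions are dense in $C_0(\RR)$. For bounded $h$, apply the result to $hk$, where $k$ is a continuous cutoff, and note that $(1-k(T_N))X_N\to(1-k(T))v$. The last vector can be made arbitrarily small.
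\end{proof}

We will use some standard facts on selfadjoint elements of the $L^2$-space of a trace, which include symmetric matrices. If $h$ is Lipschitz, then $\|h(v)-h(w)\|\le\mathrm{Lip}(h)\|v-w\|$. If $\psi$ is convex and lower semicontinuous, then $\tau(\psi(v))$ is convex in $v$ and is not increased by conditional expectations. Its gradient is $\psi'(v)$ when $\psi'$ is Lipschitz.

\begin{proposition}\label{prop:spectral}
Let $X_N\to v$ be symmetric and put $m=\langle v,J\rangle$. Let $h$ be Lipschitz, with limits $h_\pm=\lim_{u\to\pm\infty}h(u)/u$. Then $h(X_N)\to h(v^f)+h_\pm mJ$, where $\pm$ is the sign of $m$.
\end{proposition}

\begin{proof}
By the Lipschitz estimate we may assume $v\in\cD$ and $X_N=M_N(v)$. Let first $m=0$. Lemma~\ref{lem:calculus}, for left multiplication by $X_N$ acting on the identity matrix, gives the claim for bounded $h$. In particular, if we clip the eigenvalues of $X_N$ at $\pm K$, where $K>\|v\|_\op$, the result still converges to $v$. This reduces Lipschitz $h$ to bounded $h$.

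Now let $m>0$; the case $m<0$ is analogous. By the first case we may assume
$$X_N=Y_N+mN^{-1/2}\mathbf 1\mathbf 1^T,\qquad Y_N\to v^f,\qquad\|Y_N\|_\op\le K .$$
After subtracting a linear function we have $h_+=0$. One eigenvalue of $X_N$ is $m\sqrt N+O(1)$, and $h$ is $o(\sqrt N)$ there. The others lie in $[-K,K]$. So we can replace $h$ by a compactly supported function which agrees with it on $[-K,K]$. For such a function $\|h(X_N)-h(Y_N)\|\to0$, because for resolvents the difference has rank one and bounded operator norm.
\end{proof}

\begin{assumption}[Data]\label{ass:data}
The symmetric matrix $B_N=(b_{ij})$ is orthogonally invariant. Its eigenvalue distribution $\mu_N$ satisfies $\EE\, W_2(\mu_N,\mu)^2\to0$, where $W_2$ is the quadratic Wasserstein distance and $\mu$ has variance one. The labels $a_{ij}=a_{ji}$, for $i<j$, are independent copies of a real random variable $a$ of finite variance, and they are independent of $B_N$.
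\end{assumption}

We realize the data in our setting as follows. Write $B_N=ODO^T$, with $O$ Haar distributed and independent of the increasingly ordered diagonal matrix $D$. Put $Z_N=OD'O^T$, where $D'$ holds the ordered eigenvalues of an independent GOE. Then $Z_N$ is a GOE, and we take $\sqrt N(Z_N)_{ij}$ as the first component of $\omega_{ij}$. Thus $Z_N\to z$. We take $a_{ij}$ to be a function of the second component.

Let $q$ be the increasing map which carries $\semi$ to $\mu$. Quantile functions converge in $L^2$, so $\EE\|B_N-h(Z_N)\|^2\to\|q(z)-h(z)\|^2$ for bounded Lipschitz $h$. Proposition~\ref{prop:spectral} gives
$$B_N\to\fb:=q(z).$$
By \eqref{eq:wick}, polynomials in $z$ are combinations of $I$ and of series connections of copies of $z$. Hence $b:=\fb-\tau(\fb)I$ is a unit vector of $\cG$, that is, a standard Gaussian variable in the classical picture.

\begin{proposition}\label{prop:entrywise}
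Let $X_N=(x_{ij})\to v$. Let $f(u,b,a)$ be measurable and uniformly Lipschitz in $u$, with $|f(0,b,a)|\le C(1+|b|+|a|)$. Then the matrix with zero diagonal and off-diagonal entries $N^{-1/2}f(\sqrt Nx_{ij},\sqrt Nb_{ij},a_{ij})$ converges to $f(v^c,b,a)$.
\end{proposition}

\begin{proof}
For a function $F$ of the coordinates, let $F_N$ be the matrix with zero diagonal obtained by substituting $\sqrt NM_N(\Gamma)_{ij}$ for each coordinate $\Gamma$ and dividing by $\sqrt N$. Multiplication by a Gaussian variable is essentially selfadjoint on polynomials. So repeated use of Lemma~\ref{lem:calculus}, starting from $M_N(J)$, shows that $F_N\to F$ for all $F$ in the uniformly closed algebra generated by bounded continuous functions of single coordinates. This algebra is dense in $L^2$ and stable under composition with continuous functions. Approximating $v^c$, $b$ and $a$ by its elements proves the claim when $f$ is Lipschitz in all three variables. Taking $f=(|u|-K)_+$, we see in particular that $Nx_{ij}^2$, at a uniformly chosen position $i\ne j$, is uniformly integrable for large $N$. The same holds for $Nb_{ij}^2$.

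Next, $\sqrt Nb_{12}$ converges to $b$ in total variation. Indeed, the vector $(b_{12},\dots,b_{1N})$ is rotationally invariant, and its squared length $(B_N^2)_{11}-b_{11}^2$ tends to $1$ in probability. For general $f$, interpolate in $u$ between finitely many points $u_k$, and approximate each $f(u_k,b,a)$ in probability by a bounded Lipschitz function of $(b,a)$, keeping a linear growth bound. The error is small in probability, uniformly for large $N$. By uniform integrability it is small in $L^2$.
\end{proof}

\begin{remark}
For a function of $b$ alone we have $f(b)=\EE[f(b)]J+\EE[bf(b)]\,b+r$. The remainder $r$ is orthogonal to $\cG$, so by \eqref{eq:decomp} it is semicircular and free from $\fb$. This is the Gaussian equivalence principle of \cite{SW}. For what follows, it is essential that \eqref{eq:decomp} applies to every element of $\cH$, including those which are only defined implicitly.
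\end{remark}

\section{Gaussian equivalence principle}

We minimize, over all real symmetric matrices $X=(x_{ij})$, the function
\begin{equation}\label{eq:program}
\cE_N(X)=\frac1{N^2}\sum_{i\ne j}\phi\bigl(\sqrt Nx_{ij},\sqrt Nb_{ij},a_{ij}\bigr)+\frac1N\sum_i\phi_0(x_{ii})+\tr\psi(X).
\end{equation}

\begin{assumption}[Objective]\label{ass:objective}
The Borel functions $\phi(u,b,a)$, $\phi_0(u)$ and $\psi(u)$ take values in $[0,\infty]$. As functions of $u$ they are convex, lower semicontinuous and not identically infinite. Moreover:
\begin{enumerate}
\item $\inf_u\,(u^2+\phi(u,b,a))\le C(1+b^2+a^2)$;
\item $\psi(u)-\eta u^2$ is convex for some $\eta>0$, and the limits $\psi_\pm=\lim_{u\to\pm\infty}\psi(u)/u^2$ exist in $(0,\infty]$;
\item either $\psi(u)\le C(1+u^2)$, or $\phi(u,b,a)+\phi_0(u)\le C(1+u^2+b^2+a^2)$.
\end{enumerate}
\end{assumption}

Thus no smoothness is required, and either the entries or the eigenvalues may be subject to hard constraints. We put $\psi_\infty(m)=\psi_\pm m^2$ for $\pm m>0$, and $\psi_\infty(0)=0$. This is the cost of the one large eigenvalue which is created by entries of mean $m/\sqrt N$.

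The limiting program is as follows. On the classical side, let $b,g,a$ be independent, with $b$ and $g$ standard Gaussian. On the free side, let $\fb$ and $\fs$ be free, with distributions $\mu$ and $\semi$. The unknowns are a real $x\in L^2(b,g,a)$ and a selfadjoint $y\in L^2(W^*(\fb,\fs),\tau)$. Put
$$\beta=\EE[xb],\qquad \sigma=\EE[xg],\qquad \rho=\tau(y\fs).$$
We call the pair $(x,y)$ \emph{admissible} if $\sigma,\rho\ge0$ and
\begin{equation}\label{eq:admissible}
\tau(y\fb)-\tau(y)\tau(\fb)=\beta,\qquad \max(\Var x,\Var y)\le\beta^2+\sigma^2+\rho^2 .
\end{equation}
The inequality says that the part of $x$ orthogonal to $1,b,g$ has norm at most $\rho$, and that the part of $y$ orthogonal to $1,\fb,\fs$ has norm at most $\sigma$. So the admissible pairs form a convex cone. On it we consider
$$\cE(x,y)=\EE[\phi(x,b,a)]+\phi_0(\tau(y))+\tau(\psi(y))+\psi_\infty(\EE x).$$

\begin{theorem}\label{thm:main}
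Under Assumptions~\ref{ass:data} and~\ref{ass:objective}, the function $\cE$ has a minimizer $(x,y)$ among the admissible pairs, and $y$ and $\EE x$ are unique. Let $\hat X_N=(\hat x_{ij})$ be the minimizer of $\cE_N$. Then the following limits hold in probability.
\begin{enumerate}
\item $\cE_N(\hat X_N)\to\cE(x,y)$.
\item The eigenvalue distribution of $\hat X_N$ converges weakly to the distribution of $y$, and
$$\|\hat X_N-B_N\|^2\to\tau\bigl((y-\fb)^2\bigr)+(\EE x)^2 .$$
\item If $\phi$ is strictly convex in $u$, then $x$ is unique too, and the empirical distribution of the triples $(\sqrt N\hat x_{ij},\sqrt Nb_{ij},a_{ij})$, $i\neq j$, converges weakly to the distribution of $(x,b,a)$.
\end{enumerate}
\end{theorem}

The condition in (3) can always be arranged. Since $\tr X^2$ is both entrywise and spectral, a small multiple of $u^2$ can be moved from $\psi$ to $\phi$ and $\phi_0$.

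\begin{proof}
Let $\Phi_N$ be the sum of the first two terms in \eqref{eq:program}, and let $\Psi_N$ be the third. For symmetric $v\in\cH$ put
$$\Phi(v)=\EE[\phi(v^c,b,a)]+\phi_0(\langle v,I\rangle),\qquad \Psi(v)=\tau(\psi(v^f))+\psi_\infty(\langle v,J\rangle).$$
The function $\Phi+\Psi$ is proper, lower semicontinuous and strongly convex. Let $\hat v$ be its minimizer and $e$ its minimum, and let $e_N=\min\cE_N$.

\emph{Step 1: the smoothed programs.} For $\ee\in(0,1)$ we replace each of $\phi,\phi_0,\psi,\psi_\infty$ by its Moreau envelope in $u$, for instance
$$\psi^\ee(u)=\min_{u'}\Bigl(\psi(u')+\frac{(u-u')^2}{2\ee}\Bigr).$$
We mark the resulting functionals, minima and minimizers by a superscript $\ee$. The envelopes lie below the original functions, their derivatives and their square roots are Lipschitz in $u$, and $\psi^\ee$ is still strongly convex. Furthermore,
$$\lim_{u\to\pm\infty}\psi^\ee(u)/u^2=(\psi_\pm^{-1}+2\ee)^{-1}=\psi_\infty^\ee(\pm1),$$
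and by convexity $(\psi^\ee)'(u)/u$ tends to twice this number. Assumption~\ref{ass:objective}(1) provides the growth bound in Proposition~\ref{prop:entrywise}.

Choose symmetric $V_N\to\hat v^\ee$. The diagonal part of $V_N$ converges to $\langle\hat v^\ee,I\rangle I$. So Propositions~\ref{prop:spectral} and~\ref{prop:entrywise}, applied to the derivatives, give
$$\nabla(\Phi_N^\ee+\Psi_N^\ee)(V_N)\to\nabla(\Phi^\ee+\Psi^\ee)(\hat v^\ee)=0 .$$
Applied to the square roots, and combined with \eqref{eq:inner}, they give $(\Phi^\ee_N+\Psi_N^\ee)(V_N)\to e^\ee$. By strong convexity,
\begin{equation}\label{eq:smooth}
e_N^\ee\to e^\ee,\qquad\|\hat X_N^\ee-V_N\|\to0\qquad\text{in probability.}
\end{equation}

\emph{Step 2: removing the smoothing.} With high probability, $\|B_N\|$ and the average of the $a_{ij}^2$ are bounded by a constant. On this event $e_N^\ee\le e_N\le C$ by Assumption~\ref{ass:objective}, where constants now depend neither on $N$ nor on $\ee$. By the definition of the envelopes there are $X'$ and $X''$ with
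$$e_N^\ee=\Phi_N(X')+\Psi_N(X'')+\frac{\|X'-\hat X_N^\ee\|^2+\|X''-\hat X_N^\ee\|^2}{2\ee}.$$
Hence $\|X''\|\le C$, and both matrices are within $C\sqrt\ee$ of $\hat X_N^\ee$. One of the two convex functions $\Phi_N,\Psi_N$ is bounded by $C(1+\|X\|^2)$, so it is Lipschitz on balls. Therefore one of $X',X''$ satisfies $\cE_N\le e_N^\ee+C\sqrt\ee$. With strong convexity we get
$$e_N^\ee\le e_N\le e_N^\ee+C\sqrt\ee,\qquad\|\hat X_N-\hat X_N^\ee\|\le C\ee^{1/4}.$$
The same argument applies in $\cH$. Together with \eqref{eq:smooth} this shows that $e^\ee\to e$ as $\ee\to0$, and that, for any $V_N\to\hat v$,
\begin{equation}\label{eq:transfer}
e_N\to e,\qquad\|\hat X_N-V_N\|\to0\qquad\text{in probability.}
\end{equation}

\emph{Step 3: some admissible pair has $\cE\le e$.} By \eqref{eq:decomp} we can write
$$\hat v=dI+mJ+\beta b+\sigma g+\rho r,\qquad\sigma,\rho\ge0,$$
with symmetric unit vectors $g\in\cG$, $g\perp b$, and $r\in\cR$. The triple $(b,g,a)$ and the pair $(\fb,r)$ have the distributions required in the limiting program, with $r$ in the role of $\fs$. Let $x$ be the conditional expectation of $\hat v^c$ given $(b,g,a)$, and let $y$ be the conditional expectation of $\hat v^f$ onto $W^*(\fb,r)$. The first keeps the inner products with $J,b,g$, and the second keeps those with $I,b,r$. Neither increases the variance, which is $\beta^2+\sigma^2+\rho^2$ in both pictures. So $(x,y)$ is admissible, and Jensen's inequality gives
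\begin{equation}\label{eq:jensen}
\cE(x,y)\le e-\eta\|\hat v^f-y\|^2 .
\end{equation}

\emph{Step 4: every admissible pair has $\cE\ge e$.} This time we decompose the gradient
$$w=\nabla\Phi^\ee(\hat v^\ee)=-\nabla\Psi^\ee(\hat v^\ee)=d'I+m'J+\beta'b+\sigma'g'+\rho'r',$$
where $\sigma',\rho'\ge0$, and $g',r'$ are unit vectors of the same kind as $g,r$. Let $(x,y)$ be any admissible pair, with parameters $\beta,\sigma,\rho$. We realize $x$ with $g'$ as its Gaussian variable and $y$ with $-r'$ as its semicircular element, and put
$$v_1=\tau(y)I+x(b,g',a),\qquad v_2=(\EE x)J+y(\fb,-r').$$
The convexity inequalities hold on all real random variables and on all selfadjoint elements, respectively. They give
\begin{equation}\label{eq:tangent}
\cE(x,y)\ge\Phi^\ee(v_1)+\Psi^\ee(v_2)\ge e^\ee+\langle w,v_1-v_2\rangle .
\end{equation}
The vector $v_1-v_2$ is orthogonal to $I$, $J$ and $b$. Moreover $\langle g',v_1\rangle=\sigma$ and $\langle r',v_2\rangle=-\rho$. As $b,g',r'$ are orthonormal, Bessel's inequality and \eqref{eq:admissible} yield $|\langle r',v_1\rangle|\le\rho$ and $|\langle g',v_2\rangle|\le\sigma$. Thus
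$$\langle w,v_1-v_2\rangle=\sigma'\bigl(\sigma-\langle g',v_2\rangle\bigr)+\rho'\bigl(\rho+\langle r',v_1\rangle\bigr)\ge0 .$$
Letting $\ee\to0$ we obtain $\cE(x,y)\ge e$.

\emph{Step 5: conclusion.} The pair from Step 3 is a minimizer, and \eqref{eq:transfer} gives (1). The uniqueness statements follow from strict convexity. By \eqref{eq:jensen} we have $\hat v^f=y$. If $\phi$ is strictly convex, equality in Jensen's inequality also forces $\hat v^c=x$. Now (2) and (3) follow from \eqref{eq:transfer} and \eqref{eq:inner}, if we apply Propositions~\ref{prop:spectral} and~\ref{prop:entrywise} to bounded Lipschitz test functions and pair the results with $I$ and $J$.
\end{proof}

\begin{remark}[Form of the minimizer]
Suppose that $\phi,\phi_0,\psi$ have uniformly Lipschitz derivatives in $u$, and that $\phi$ is strictly convex. Then Step 4 needs no smoothing, and for the minimizing pair equality in \eqref{eq:tangent} forces $\hat v=dI+mJ+\beta b+\sigma g'-\rho r'$. If $\sigma,\rho>0$, we can eliminate $r'$, or $g'$, between this formula and the one for $w$. We find
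$$\partial_u\phi(x,b,a)+c_0x=c_1+c_2b+c_3g,\qquad \psi'(y)+c_4y=c_5+c_6\fb+c_7\fs,$$
with constants $c_k$, where $c_0,c_4\ge0$. So the entries of $\hat X_N$ behave like the solution of a scalar problem in Gaussian noise. Its eigenvalues behave like an increasing function of a linear combination of $B_N$ and an independent GOE.
\end{remark}

\section{Example of the Lov\'asz theta function}

For a graph $G$ on $N$ vertices, $\vartheta(G)$ is the minimum of the largest eigenvalue over all symmetric matrices which equal $1$ on the diagonal and on the non-edges. We need two of its properties \cite{Lov,Knu}. With $\bar G$ the complement and $G[S]$ the subgraph induced on $S$,
\begin{equation}\label{eq:lovasz}
\vartheta(G)\,\vartheta(\bar G)\ge N,\qquad\vartheta(G)\le\vartheta(G[S])+\vartheta(G[S^c]).
\end{equation}

\begin{theorem}\label{thm:theta}
For $p\in(0,1)$, define $u\in(-2,2)$ and $m_\pm$ by
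$$p=\frac1{6\pi}\int_{-2}^u(4-t^2)^{3/2}\,dt,\qquad m_\pm=\int\max(\pm(t-u),0)\,d\semi(t).$$
Then, in probability,
$$\frac{\vartheta(G(N,p))}{\sqrt N}\to\lambda(p):=\sqrt{\frac{m_+}{m_-}}.$$
\end{theorem}

For instance, $\lambda(1/2)=1$, $\lambda(0.3)\approx1.79$ and $\lambda(0.1)\approx4.34$.

Theorem~\ref{thm:main} does not control single eigenvalues. We close this gap with a small reserve of independent edges. Independent batches were used in a similar spirit by Gross \cite{Gro}, and the use of Grothendieck's theorem to discard a few indices is as in \cite{LLV}.

\begin{lemma}\label{lem:reserve}
For $\alpha,\ee\in(0,1)$ there is $\ee'>0$ with the following property. Let $E$ be a symmetric matrix with $\|E\|\le\ee'$, and let $A$ be the adjacency matrix of an independent $G(N,\alpha)$. With probability at least $1-e^{-N}$ there is a coordinate projection $P$ with
$$\tr P\ge1-\ee,\qquad\|P(E-\alpha^{-1}A\circ E)P\|_\op\le\ee .$$
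\end{lemma}

\begin{proof}
Put $E'=E-\alpha^{-1}A\circ E$. Its entries above the diagonal are independent and centered, and $\sum_i|E'_{ii}|\le N\ee'$. By Hoeffding's inequality and a union bound, with probability at least $1-e^{-N}$ we have $\xi^TE'\zeta\le CN\ee'/\alpha$ for all $\xi,\zeta\in\{\pm1\}^N$. Grothendieck's theorem in its factorization form \cite{Pis} then provides probability vectors $\pi,\pi'$ such that
$$|\xi^TE'\zeta|\le\frac{C'N\ee'}\alpha\Bigl(\sum_i\pi_i\xi_i^2\Bigr)^{1/2}\Bigl(\sum_i\pi_i'\zeta_i^2\Bigr)^{1/2}\qquad\text{for all }\xi,\zeta\in\RR^N .$$
We discard the at most $\ee N$ indices with $\max(\pi_i,\pi_i')>2/(\ee N)$. The remaining submatrix has operator norm at most $2C'\ee'/(\alpha\ee)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
Replacing $p$ by $q=1-p$ changes the sign of $u$, so $\lambda(p)\lambda(q)=1$. By the first inequality in \eqref{eq:lovasz}, it suffices to prove the upper bound for every $p$.

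We first construct an admissible pair. Let the label $a$ be $1$ with probability $p$, and $0$ otherwise. We have $\tau(\fs(\fs-u)_+)=q$, since both sides vanish at $u=2$ and have the same derivative in $u$. Put $c=(m_+m_-)^{-1/2}$ and
$$y=\lambda(p)-c\,(-\fs-u)_+ .$$
Using $m_-=m_++u$ we find
$$\tau(y)=0,\qquad\rho=cq,\qquad\Var y=c^2(q-um_+-m_+^2)=c^2q-1 .$$
Define $\sigma\ge0$ by $\sigma^2=\Var y-\rho^2=c^2pq-1$. Let $x=1$ if $a=0$, and $x=(\sigma g-q)/p$ if $a=1$. Then $\EE x=0$, $\beta=0$, $\EE[xg]=\sigma$ and
$$\Var x=(q+\sigma^2)/p=c^2q-1 .$$
So $(x,y)$ is admissible, and $y\le\lambda(p)$.

Now take $p_1<p$ and write $G(N,p)$ as the union $G$ of independent graphs $G_1\sim G(N,p_1)$ and $G_2\sim G(N,\alpha)$. We apply Theorem~\ref{thm:main} with the edge indicators of $G_1$ as labels; the matrix $B_N$ plays no role. Let $\phi$ and $\phi_0$ take only the values $0$ and $\infty$, so as to impose $\sqrt Nx_{ij}=1$ on the non-edges of $G_1$ and $x_{ii}=0$. Let
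$$\psi(t)=t^2+K(t-\lambda(p_1))_+^2 .$$
The pair constructed above, for $p_1$, bounds the limiting minimum independently of $K$. Given $\ee>0$, we can therefore choose $K$ so large that $E=(\hat X_N-\lambda(p_1))_+$ satisfies $\|E\|\le\ee'$ with high probability.

Apply Lemma~\ref{lem:reserve} with the adjacency matrix $A$ of $G_2$, and let $S$ be the set of retained indices. The matrix
$$X'=\hat X_N-\alpha^{-1}A\circ E=(\hat X_N-E)+(E-\alpha^{-1}A\circ E)$$
has zero diagonal and equals $N^{-1/2}$ on the non-edges of $G$. Its restriction to $S$ has largest eigenvalue at most $\lambda(p_1)+\ee$. Hence
$$\vartheta(G[S])\le(\lambda(p_1)+\ee)\sqrt N+1 .$$
For $S^c$ we use the matrix which is $1-1/p$ on the edges of $G$ and $1$ elsewhere. Its entries above the diagonal are independent, bounded and centered. A fixed principal submatrix of size $k$ has operator norm at most $C_p(\sqrt k+t)$ with probability at least $1-4e^{-t^2}$, see \cite[Section~4.4]{Ver}. A union bound over all sets of at most $\ee N$ vertices gives
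$$\vartheta(G[S^c])\le C_p'\sqrt{N\ee\log(e/\ee)}$$
with high probability. We add the two bounds, using \eqref{eq:lovasz}, and let first $\ee\to0$ and then $p_1\to p$.
\end{proof}

\section{Example of matrix completion}

Let $B_N$ be as in Assumption~\ref{ass:data}, and suppose that
$$k_+=\mu((0,\infty)),\qquad k_-=\mu((-\infty,0)),\qquad k_0=\mu(\{0\})$$
are all positive. The typical case is a matrix of rank $(k_++k_-)N$. We observe the diagonal of $B_N$ and its entries on the edges of an independent $G(N,p)$. Let $\hat X_N$ be any symmetric matrix which agrees with the observations and has the smallest possible nuclear norm $\tr|X|$. Put
\begin{equation}\label{eq:delta}
\delta=1-k_0^2+\min_{t_-\le t_+}\Bigl(k_+t_+^2+k_-t_-^2+k_0\int\dist\bigl(\sqrt{k_0}\,u,[t_-,t_+]\bigr)^2d\semi(u)\Bigr).
\end{equation}

\begin{theorem}\label{thm:completion}
\begin{enumerate}
\item If $p<\delta$, there is $c>0$ such that, with high probability, $\tr|\hat X_N|\le\tr|B_N|-c$. In particular $\|\hat X_N-B_N\|\ge c$.
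\item If $p>\delta$, then, in probability,
$$\tr|\hat X_N|-\tr|B_N|\to0\qquad\text{and}\qquad\frac1{N^2}\sum_{i,j}\sqrt N\,|\hat x_{ij}-b_{ij}|\to0 .$$
\end{enumerate}
\end{theorem}

For $k_+=k_-$ the minimum is attained at $t_-=-t_+$, and \eqref{eq:delta} is the curve of \cite{DGM} for square matrices.

\begin{proof}
We may assume $p<1$. Let $Q_+,Q_-,Q_0$ be the spectral projections of $\fb$ with traces $k_+,k_-,k_0$. The subdifferential $\partial$ of $\tau(|\cdot|)$ at $\fb$ consists of the elements $Q_+-Q_-+w$ with $-Q_0\le w\le Q_0$. The closed convex cone $\RR1+\RR_+\partial$ thus consists of the elements $t_+Q_++t_-Q_-+w$ with $t_-Q_0\le w\le t_+Q_0$. The compression $Q_0\fs Q_0$ is semicircular of variance $k_0$ in the compressed algebra \cite{NS}. So $\delta$ is the squared distance from $\fs$ to this cone.

Write the projection of $\fs$ onto the cone as $t_0+tv$ with $v\in\partial$, and let $h=\fs-t_0-tv$. Then $h$ is orthogonal to $1$ and to the projection, and $\langle h,v'\rangle\le0$ for all $v'\in\partial$. Some element of $\partial$ has positive inner product with $\fs$, so $\delta<1$ and $t>0$. It follows that $\tau(h\fs)$ and $\tau(v\fs)$ are positive, with
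\begin{equation}\label{eq:angles}
\tau(h\fs)^2=\delta\Var h,\qquad\tau(v\fs)^2=(1-\delta)\Var v .
\end{equation}

We use the following construction twice. Let $\chi$ be a $\{0,1\}$-valued function of the label, with mean $\pi$, and let $y$ satisfy $\rho\ge0$ and $\rho^2>(1-\pi)\Var y$. Let $\beta$ be the covariance of $y$ and $\fb$, and put
\begin{equation}\label{eq:mask}
\sigma=(\Var y-\beta^2-\rho^2)^{1/2},\qquad x=\chi\cdot(\beta b+\sigma g)/\pi .
\end{equation}
Then $\EE x=0$ and $\Var x=(\Var y-\rho^2)/\pi<\Var y$. So $(x,y)$ is admissible, with room to spare in the variance of $x$.

(1) The derivative of $\tau(|\cdot|)$ at $\fb$ in the direction $h$ is at most zero. In the direction $\tau(\fb)-\fb$ it is at most $|\tau(\fb)|-\tau(|\fb|)<0$. So it is negative in the direction $y=h+\ee(\tau(\fb)-\fb)$. For small $\ee>0$, \eqref{eq:angles} allows us to use \eqref{eq:mask} with $\chi$ the indicator of an unobserved entry, for which $\pi=1-p$. For small $\ee_1>0$ the pair $(b+\ee_1x,\fb+\ee_1y)$ is admissible, and $\tau(|\fb+\ee_1y|)<\tau(|\fb|)$.

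Apply Theorem~\ref{thm:main} with $\psi(u)=|u|+\eta u^2$ for small $\eta$, and with the constraints that the observed off-diagonal entries are correct and that $x_{ii}=\tau(\fb)$. It produces matrices of nuclear norm at most $\tr|B_N|-2c$. Replacing their diagonal by that of $B_N$ changes the nuclear norm by $o(1)$.

(2) Take $p_1\in(\delta,p)$, and write the graph of observations as the union of independent graphs $G_1\sim G(N,p_1)$ and $G_2,G_3\sim G(N,\alpha)$. Let $\mathcal F$ be the set of symmetric matrices $\Delta$ which vanish on the diagonal and on $G_1\cup G_2$, and which satisfy $\tr|B_N+\Delta|\le\tr|B_N|$. Let $\Xi=(\xi_{ij}/\sqrt N)$ be a symmetric matrix of further independent uniform signs, with zero diagonal. We claim that, in probability,
\begin{equation}\label{eq:width}
\sup_{\Delta\in\mathcal F}\bigl(\tr|B_N|-\tr|B_N+\Delta|\bigr)\to0,\qquad\sup_{\Delta\in\mathcal F}\tr(\Xi\Delta)\to0 .
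\end{equation}

Let the label encode the sign $\xi$ and the edge indicator $\chi$ of $G_1$. By \eqref{eq:angles} we can use \eqref{eq:mask} with $y=v$. The pair $(x+\kappa\xi,v)$ is then admissible for $\kappa=0$ and for some fixed $\kappa=\kappa_0>0$. For each of these two values we apply Theorem~\ref{thm:main} with
$$\psi(u)=\gamma u^2+\gamma^{-1}\dist(u,[-1,1])^2,\qquad\phi=\gamma\bigl(u-b/(2\gamma)\bigr)^2,$$
and with the constraints $x_{ii}=\tau(v)$ and $\sqrt Nx_{ij}=\kappa\xi_{ij}$ on the non-edges of $G_1$. Write the minimizer as $X=V+E$, where $V$ is obtained by clipping the eigenvalues at $\pm1$. We expand the square in $\phi$ and use $\tau(v\fb)=\tau(|\fb|)$. Comparison with our admissible pair shows that, with high probability,
$$\gamma^{-1}\|E\|^2-\tr(XB_N)\le3\gamma-\tr|B_N| .$$
Since $\tr(VB_N)\le\tr|B_N|$, this implies $\|E\|\le C\gamma$ and $\tr(VB_N)\ge\tr|B_N|-C\gamma$.

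Given $\ee>0$, take $\gamma$ small and apply Lemma~\ref{lem:reserve} with the adjacency matrix $A$ of $G_2$. We get a coordinate projection $P$ with $\tr P\ge1-2\ee$ which works for both values of $\kappa$. The matrix $X'=X-\alpha^{-1}A\circ E$ agrees with $\kappa\Xi$ on the non-edges of $G_1\cup G_2$, and $\|P(X'-V)P\|_\op\le\ee$. Also $\tr|B_N-PB_NP|\le C\sqrt\ee$, by the Cauchy--Schwarz inequality. Pairing $PX'P$ with $Y=B_N+\Delta$ gives, for all $\Delta\in\mathcal F$,
\begin{equation}\label{eq:certificate}
\tr|B_N|\ge\tr|Y|\ge\tr|PYP|\ge\tr|B_N|+\kappa\tr(\Xi P\Delta P)-C\sqrt\ee .
\end{equation}
The case $\kappa=0$ proves the first half of \eqref{eq:width}.

For contractions $U,U'$ and real $c^2+c'^2=1$, the matrix $cUP+c'U'P^\perp$ is a contraction. By duality, $(\tr|Y|)^2\ge(\tr|YP|)^2+(\tr|YP^\perp|)^2$, and the same holds for multiplication from the left. So the case $\kappa=0$ also gives $\tr|Y-PYP|\le C\ee^{1/4}$, and hence $\tr|\Delta-P\Delta P|\le C\ee^{1/4}$. Since $\|\Xi\|_\op\le C$ with high probability, the case $\kappa=\kappa_0$ of \eqref{eq:certificate} now yields $\tr(\Xi\Delta)\le C\ee^{1/4}$. This proves \eqref{eq:width}.

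The second supremum in \eqref{eq:width} lies between $0$ and $2\|\Xi\|_\op\|B_N\|$, so it also tends to zero in expectation. The set $\mathcal F$ is independent of $\Xi$ and of the adjacency matrix $A'$ of $G_3$. Symmetrization and the contraction principle for Rademacher sums \cite[Theorem~4.12]{LT} give
$$\EE\sup_{\Delta\in\mathcal F}N^{-3/2}\sum_{i<j}(\alpha-A'_{ij})|\Delta_{ij}|\le C\,\EE\sup_{\Delta\in\mathcal F}\tr(\Xi\Delta)\to0 .$$
The matrix $\Delta=\hat X_N-B_N$ belongs to $\mathcal F$ and vanishes on $G_3$. For it, the sum on the left equals $\alpha\sum_{i<j}|\Delta_{ij}|$, which finishes the proof.
\end{proof}

\section{Concluding remark}

Theorem~\ref{thm:completion} gives recovery with vanishing average error. We have not shown that $\hat X_N=B_N$ holds exactly above the threshold. Also, Theorem~\ref{thm:main} allows hard constraints on one side only, and our way around this in the two examples needs a positive fraction of unconstrained entries. It would be interesting to have a general theorem with hard constraints on both sides; it would cover, for example, the variants of the theta function with sign conditions on the entries.

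\appendix

\section{Products of network matrices}\label{app:products}

Here we prove Proposition~\ref{prop:products}. The cases with a factor $I$ or $J$ are immediate. Entrywise multiplication by a component of $\omega_{ij}$ only changes the function on the direct edge, and the formula is then exact. So we consider two networks $\Gamma$ and $\Lambda$, where for the entrywise product $\Gamma$ is a strand.

\subsection{The order of a term}
Take any simple graph with edge functions, and fix the indices of some vertices, the roots. Suppose that there are $n$ other vertices, of which $n_0$ are isolated. Then the sum, over all injective extensions, of the product of the edge functions has $L^2$-norm
\begin{equation}\label{eq:order}
O(N^{(n+n_0)/2}).
\end{equation}
Indeed, the isolated vertices give a factor of at most $N^{n_0}$. The remaining $O(N^{n-n_0})$ summands are orthonormal, up to a bounded number of repetitions.

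In a product of the sums for $\Gamma$ and $\Lambda$, we sort the pairs of injections according to which vertices receive the same index. Let $K$ be the set of these common vertices, not counting the terminals which are identified by the definition of the product. On a common edge we expand the product of the two edge functions in Hermite polynomials. The constant term erases the edge; it is $1$ if the functions agree and $0$ otherwise. We obtain finitely many terms of the form \eqref{eq:order}. In such a term, let $U$ be the set of isolated vertices which are not roots. All edges at these vertices have been erased, so we have:
\begin{itemize}
\item[$(*)$] a vertex of $U$ belongs to both networks, and it has in both the same neighbours, joined to it by the same edge functions.
\end{itemize}

\subsection{The entrywise product}
A term of $NM_N(\Gamma)_{ij}M_N(\Lambda)_{ij}$ has order $N^{(|U|-|K|)/2}$, and $U\subset K$. So it survives only if $U=K$. The case $K=\emptyset$ gives the parallel connection of $\Gamma$ and $\Lambda$. Otherwise, by $(*)$, the set $K$ is closed under taking inner neighbours in both networks. Thus $\Gamma$ is matched isomorphically with one strand $\Lambda_k$ of $\Lambda$, and both are erased. The sum over the isolated vertices cancels their normalization up to a factor $1+O(1/N)$, and there are $\langle\Gamma,\Lambda_k\rangle$ isomorphisms. These are exactly the terms in
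$$g_\Gamma\,:\!\prod_lg_{\Lambda_l}\!:\;=\;:\!g_\Gamma\prod_lg_{\Lambda_l}\!:+\sum_k\langle\Gamma,\Lambda_k\rangle:\!\prod_{l\ne k}g_{\Lambda_l}\!:\;.$$

\subsection{The matrix product}
Let $c$ be the middle vertex, which is the sink of $\Gamma$ and the source of $\Lambda$. The roots are the source $o$ of $\Gamma$ and the sink $o'$ of $\Lambda$. We have $U\subset K\cup\{c\}$. For $i\ne j$, a term of $\sqrt N(M_N(\Gamma)M_N(\Lambda))_{ij}$ again has order $N^{(|U|-|K|)/2}$.

Suppose that $c\notin U$. Then the term survives only if $U=K$. A vertex of $K$ is joined to $o$ by a path in $\Gamma$ which avoids $c$. By $(*)$ this whole path would lie in $U$, which is impossible for the root $o$. So $K=\emptyset$, and we get the series connection $\Gamma\Lambda$.

Suppose that $c\in U$. Then the term survives only if $|K\setminus U|\le1$. By $(*)$, every path from $c$ to $o$ in $\Gamma$, and every path from $c$ to $o'$ in $\Lambda$, first leaves $U$ at a vertex of $K\setminus U$. So $K\setminus U$ consists of exactly one vertex $w$, which lies on all these paths. Cutting at $w$ gives factorizations $\Gamma=\Gamma'\Gamma''$ and $\Lambda=\Lambda''\Lambda'$. All vertices of $\Gamma''$ and $\Lambda''$ other than $w$ can be reached from $c$ without passing $w$, so they lie in $U$. Every remaining vertex other than $w$ is joined to a root by a path avoiding $w$, so it is not in $U$. Thus $(\Gamma'')^T$ is matched isomorphically with $\Lambda''$, both are erased, and nothing else is identified. As before, this contributes $\langle(\Gamma'')^T,\Lambda''\rangle M_N(\Gamma'\Lambda')$. We have now found all terms of \eqref{eq:wick} except the one with $\Gamma'=\Lambda'=I$.

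For $i=j$ there is a single root, and a term of $(M_N(\Gamma)M_N(\Lambda))_{ii}$ has order $N^{(|U|-|K|-1)/2}$. It survives only if $U=K\cup\{c\}$. By $(*)$, all vertices other than the root then lie in $U$, so $\Gamma^T$ is matched isomorphically with $\Lambda$. This gives the missing term $\langle\Gamma^T,\Lambda\rangle I$. In all cases the discarded terms form a matrix $R_N$ with $\EE\|R_N\|^2=O(1/N)$. \qed

\end{document}
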